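\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Oe}{\mathcal{O}_\epsilon}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\kb}{\overline{\kappa}}

\begin{document}

\title{Integral Bases from the Equation Alone in Deterministic Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Let $k$ be a perfect field and let $f\in k[t][x]$ be a monic separable polynomial defining a function field, of degree $d$ in $x$ and $n$ in $t$, whose index has degree $h_D$. We give a deterministic algorithm which takes only $f$ as input and computes a triangular integral basis with $(dn+d\,h_D)^{1+o(1)}$ operations in $k$, in every characteristic. This is almost linear in the size of the input plus the size of the output. Poteaux and Weimann reached a cost almost linear in $d\,h_D$ when the characteristic is zero or large and a squarefree factorisation of the index is supplied. The main step here is to locate the singular fibres of a plane curve without random choices and without computing its discriminant.
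\keywords{Function fields, Integral bases, Singular locus, Complexity.}
\end{abstract}

\section{Introduction}

Let $k$ be a perfect field of characteristic $p\ge0$, let $A=k[t]$ and $K=k(t)$. We consider a function field $L=K(\theta)$, where $\theta$ is a root of a monic, separable and irreducible polynomial $f\in A[x]$ of degree $d\ge2$ in $x$ and $n\ge1$ in $t$. The integral closure $B$ of $A$ in $L$ has a \emph{triangular} $A$-basis
\[
\left(1,\frac{g_1(\theta)}{a_1},\ldots,\frac{g_{d-1}(\theta)}{a_{d-1}}\right),
\]
with $g_i\in A[x]$ monic of degree $i$ and monic denominators $a_1\mid\cdots\mid a_{d-1}$ in $A$.

Poteaux and Weimann \cite{PoWe24} compute such a basis in time almost linear in its size under two hypotheses: $p=0$ or $p>d$, and a squarefree factorisation of the index is part of the input. This paper removes both hypotheses, and the algorithm remains deterministic.

\paragraph{Model of computation.}
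As in \cite{PoWe24}, algorithms are computation trees \cite[Section 4.4]{BuClSh97} and only operations in $k$ are counted. If $p>0$, extracting a $p$-th root counts as one operation. This operation cannot be avoided: for $f=x^p+t^2x-b^p$ with $b\neq0$, the numerator $g_{\lceil p/2\rceil}$ is congruent to $(x-b)^{\lceil p/2\rceil}$ modulo $t$, and reveals $b$.

The notation $\Ot$ hides logarithmic factors and $\Oe(T)$ stands for $\Oc(T^{1+o(1)})$. The factor $T^{o(1)}$ can be taken nondecreasing in $T$, so that such bounds can be summed. We use freely the softly linear algorithms for univariate polynomials \cite{GaGe13}, including squarefree factorisation in any characteristic \cite{Le08}.

\paragraph{Discriminant and index.}
The index of $f$ is $D=a_1\cdots a_{d-1}$, and its square divides the discriminant $\Delta$ of $f$. Let $h_D$ and $h_\Delta$ be their degrees, so that $2h_D\le h_\Delta\le2dn$. Let $h_{red}$ be the number of multiple roots of $\Delta$. The input has size $\Theta(dn)$. Once $g_i$ is reduced modulo $a_i$, the output has size $\Oc(d\,h_D)$, and this bound is attained \cite{PoWe24}.

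\paragraph{Global integral basis computation.}
We prove the following.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given only $f$, computes a triangular integral basis of $L/K$ and the index $D$ with
\[
\Oe(dn+d\,h_D)
\]
operations in $k$, whatever the characteristic of $k$.
\end{theorem}

The bounds of \cite[Theorem 1 and Corollary 1]{PoWe24} are $\Oe(d\,h_D)$ given a squarefree factorisation of $D$, $\Oe(d\,h_D+d\,h_{red})$ given one of $\Delta$, and $\Oe(d\,h_\Delta)$ given only $f$. Each of them has an extra term $h_D^2$ when $0<p\le d$. The term $dn$ in Theorem~\ref{thm:main} is the cost of reading $f$.

\begin{example}
Let $p\ne2$ and $f=g(t,x^2)$, where $g$ is a generic monic polynomial of degree $d/2\ge2$ with coefficients of degree $n$. The affine curve $f=0$ is smooth, so $h_D=0$. But the square of the discriminant of $g$ divides $\Delta$, so $h_{red}$ has order $dn$. The bound of \cite{PoWe24} has order $d^2n$ even if $\Delta$ is given, while Theorem~\ref{thm:main} gives $\Oe(dn)$.
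\end{example}

The auxiliary input is removed by the next result.

\begin{theorem}\label{thm:radical}
The radical of $D$ can be computed from $f$ deterministically with $\Oe(dn)+\Ot(d\,h_D)$ operations in $k$, or by a Las Vegas algorithm with $\Oe(dn)$ expected operations. Whether $B=A[\theta]$, that is, whether the affine curve $f=0$ is smooth, can be decided deterministically with $\Oe(dn)$ operations.
\end{theorem}

These results are asymptotic, and we make no claim of practical efficiency.

\paragraph{The case of number fields.}
We do not treat $A=\mathbb Z$. Without auxiliary input, computing a ring of integers is as hard as finding the largest square divisor of an integer \cite{BuLe94}, for which no polynomial time algorithm is known.

\paragraph{Previous results.}
Integral bases are usually obtained from Puiseux series \cite{Ho94,BoDeLaPf22,Abe20} or from the OM algorithm \cite{GuMoNa15,Ba16,St18}, starting from the prime factors of the discriminant or from the singular locus. The bounds of \cite{PoWe24} combine the fast OM algorithm \cite{PoWe22} with the MaxMin algorithm of Stainsby \cite{St18}.

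Over finite fields, the modular composition of Kedlaya and Umans \cite{KeUm11} gives almost linear bit complexity for triangular sets \cite{PoSc13} and generic resultants \cite{HoLe21a}. Villard \cite{Vi23} deduced a Monte Carlo algorithm for the last invariant factor of a Sylvester matrix, and its relevance to integral bases is pointed out in \cite{PoWe24}. This is the closest work to Theorem~\ref{thm:radical}. Over an arbitrary field, Neiger, Salvy, Schost and Villard compose in degree $N$ with $\Oc(N^{1.43})$ expected operations \cite{NSSV24}, or $\Oc(N^{1.343})$ for generic inputs \cite{NSSV26}. These exponents are too large for our purpose, so we prove the composition bound that we need.

\paragraph{Summary of our strategy.}
\begin{enumerate}
\item We embed the singular points in an algebra of dimension $\Oc(dn)$ with fast arithmetic, and compute minimal polynomials there, following Shoup \cite{Sh94} and Villard \cite{Vi23}. That approach uses random coordinates and a random linear form. We replace the first choice by a search whose length is controlled by $h_D$, and the second by a doubling argument on monomial multiples of one fixed form.
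\item Above each root of $D$, we separate the branches by shifts and monomial substitutions, as in Hamburger--Noether and rational Puiseux expansions \cite{Ca80,Du89}. A variant of Newton's method for multiple roots finds the shifts in any characteristic. As in \cite{St18}, the numerators are products of polynomials attached to the resulting tree.
\item We treat conjugate roots together by the directed evaluation of van der Hoeven and Lecerf \cite{HoLe20}, and glue the local bases by Chinese remaindering.
\end{enumerate}

\paragraph{Organisation of the paper.}
Section~\ref{sec:algebras} contains the tools on finite algebras. Section~\ref{sec:radical} computes the radical of the index. Section~\ref{sec:local} describes the local triangular bases. Section~\ref{sec:complexity} bounds their cost and proves Theorem~\ref{thm:main}. Section~\ref{sec:example} works out an example.

\section{Computing in finite algebras}\label{sec:algebras}

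We assume that as many distinct elements of $k$ as needed are available. This assumption is removed at the end of Section~\ref{sec:complexity}. In this section, $\Lambda$ is a commutative $k$-algebra.

\subsection{Multipoint evaluation}

Van der Hoeven and Lecerf \cite{HoLe21b} evaluate multivariate polynomials by a remainder tree, after a costly precomputation on the points. To make such a precomputation cheap, we move the points infinitesimally close to a grid, as in Strassen's removal of divisions \cite{St73}, and we lift linearly as in \cite{Di82}.

\begin{proposition}\label{prop:multipoint}
Let $m\ge2$ and let $\ell$ be a power of two. A polynomial $\Phi\in\Lambda[x_1,\ldots,x_m]$ with partial degrees $<\ell$ can be evaluated at $\ell^m$ points of $\Lambda^m$ with $m^{\Oc(m)}\ell^{m+5}$ operations in $\Lambda$. Apart from computations which depend only on the points, the algorithm is linear in $\Phi$.
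\end{proposition}

\begin{proof}
Index the points $P_a$ by $a\in\{0,\ldots,\ell-1\}^m$. Fix distinct $\xi_0,\ldots,\xi_{\ell-1}\in k$ and put
\[
\xi_a=(\xi_{a_1},\ldots,\xi_{a_m}),\qquad P_a(\varepsilon)=\xi_a+\varepsilon(P_a-\xi_a).
\]
The polynomial $\Phi(P_a(\varepsilon))$ has degree $<m\ell$ in $\varepsilon$. It is therefore enough to compute it in $R=\Lambda[\varepsilon]/(\varepsilon^{m\ell})$ and to add its coefficients. Cut the index set recursively into dyadic cubes. For each cube $Q$ of side $r\ge2$, we use polynomials $I_{Q,1},\ldots,I_{Q,m}$ over $R$, with partial degrees $<r$, such that $x_i^{mr}-I_{Q,i}$ vanishes at $P_a(\varepsilon)$ for all $a\in Q$.

\emph{Evaluation on $Q$.} Suppose these polynomials known for $Q$ and its subcubes, and let $W$ have partial degrees $<2mr$. If $r=1$, evaluate directly. Otherwise write $W=W_0+\sum_i x_i^{mr}W_i$, where $W_0$ collects the terms with partial degrees $<mr$, and replace $W$ by $W_0+\sum_iI_{Q,i}W_i$. The values on $Q$ are unchanged. Since $I_{Q,i}$ has total degree $<mr$, the total degree of the unreduced part drops. After at most $2m^2r$ rounds all partial degrees are $<mr$, and we recurse on the $2^m$ subcubes. With Kronecker substitution, a round takes $m^{\Oc(m)}r^{m+1}$ operations in $R$. The whole evaluation thus takes $m^{\Oc(m)}r^{m+2}$.

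\emph{Computation of $I_{Q,i}$.} We treat small cubes first. Using the subcubes of $Q$, we can already evaluate on $Q$ any polynomial with partial degrees $<r$. Start from $I=0$. Compute the values of $x_i^{mr}-I$ at the $P_a(\varepsilon)$, interpolate these values on the grid $(\xi_a)_{a\in Q}$, and add the interpolant to $I$. As $P_a(\varepsilon)\equiv\xi_a\bmod\varepsilon$, each pass increases the $\varepsilon$-adic order of the values. After $m\ell$ passes we have $I=I_{Q,i}$.

Summing over the cubes gives $m^{\Oc(m)}\ell^{m+3}$ operations in $R$, each of which costs $\Oc(m^2\ell^2)$ operations in $\Lambda$. \qed
\end{proof}

\subsection{Composition and annihilators}

\begin{definition}\label{def:box}
A \emph{box algebra} is a quotient $\Ac$ of $\Lambda[z_1,\ldots,z_r]$, $r\le4$, by one of the following:
\begin{enumerate}
\item[(i)] a reduced triangular set, whose $i$-th element is monic of degree $n_i$ in $z_i$;
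\item[(ii)] for $r=2$, a pair $(z_1^{n_1}-R_1,\,z_2^{n_2}-R_2)$ such that all monomials of $R_1$ and $R_2$ have weight $\le1/2$, the weight of $z_1^iz_2^j$ being $i/n_1+j/n_2$.
\end{enumerate}
\end{definition}

In both cases the leading monomials $z_i^{n_i}$ are coprime, so the monomials with exponents $<n_i$ form a basis. Let $N=\prod n_i$ and let $\lambda:\Ac\to\Lambda$ extract the coefficient of $\prod z_i^{n_i-1}$. We use two facts.

First, a polynomial with partial degrees $\le Mn_i$ is reduced by a linear algorithm in $M^{\Oc(1)}\Ot(N)$ operations. In case (i), use fast division in one variable after another. In case (ii), substitute $R_i$ for $z_i^{n_i}$ as in the previous proof; each round lowers the weight of the unreduced part by at least $1/2$.

Second, $\lambda(g\Ac)=0$ implies $g=0$. In case (i), $\lambda$ is a composite of univariate forms which are nondegenerate. In case (ii), multiply $g\neq0$ by the monomial which brings one of its terms of largest weight to $z_1^{n_1-1}z_2^{n_2-1}$. No other term contributes to $\lambda$, because reduction lowers weights.

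The next proof is the reduction of Kedlaya and Umans \cite{KeUm11}; see also \cite{PoSc13,Vi23}.

\begin{proposition}\label{prop:composition}
Let $g,u_1,\ldots,u_c$ lie in a box algebra $\Ac$, with $c\le5$, and let $M=M_1\cdots M_c$. With $\Oe(N+M)$ operations in $\Lambda$, one can compute
\begin{enumerate}
\item $\Phi(u_1,\ldots,u_c)$, for a polynomial $\Phi$ with partial degrees $<M_1,\ldots,M_c$;
\item all the values $\lambda(g\,u_1^{j_1}\cdots u_c^{j_c})$ with $0\le j_i<M_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ell=2^{\lceil\sqrt{\log_2(N+M)}\rceil}$. Writing exponents in base $\ell$ turns $\Phi$ into a polynomial $\Phi'$ with partial degrees $<\ell$ in $m=\Oc(\log\ell)$ variables, with $\ell^m\le M\ell^{\Oc(1)}$. We must substitute the elements $u_i^{\ell^j}$ in $\Phi'$. Compute their reduced representatives by squaring. Substituting these in $\Phi'$ gives a polynomial with partial degrees $<m\ell n_i$. We find it by evaluation and interpolation on a grid of $(m\ell)^rN$ points, applying Proposition~\ref{prop:multipoint} to batches of $\ell^m$ points, and we reduce it. The cost is $m^{\Oc(m)}\ell^{\Oc(1)}(N+M)$, which proves Point 1. The map $\Phi\mapsto\lambda(g\,\Phi(u_1,\ldots,u_c))$ is thus computed by a linear algorithm, and transposing it \cite[Theorem 13.20]{BuClSh97} proves Point 2. \qed
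\end{proof}

We now avoid the random linear form which is commonly used to compute minimal polynomials.

\begin{proposition}\label{prop:ann}
Let $\Ac$ be a box algebra over a field $\kappa\supset k$ and let $u,g\in\Ac$. The monic generator $\mu$ of $\{\chi\in\kappa[T]:\chi(u)g=0\}$ can be computed deterministically with $\Oe(N)$ operations in $\kappa$. If $\Ac=\kappa[u]$, then $g$ can be written as a polynomial in $u$ within the same cost.
\end{proposition}

\begin{proof}
Let $E_M$ be the set of monomials $z_1^{i_1}\cdots z_r^{i_r}$ with $\prod(i_j+1)\le M$, and let $V_M\subset\Ac$ be the $\kappa[u]$-module that they generate. Let $\mu_M$ be the monic generator of $\{\chi:\lambda(\chi(u)gV_M)=0\}$. Clearly $\mu_M\mid\mu_{2M}\mid\mu$. We claim that
\begin{equation}\label{eq:defect}
\deg\mu-\deg\mu_M\le N/(M+1).
\end{equation}
Let $\pi$ be the $(M+1)$-th largest invariant factor of the $\kappa[T]$-module $\Ac$, where $T$ acts as $u$ (take $\pi=1$ if there are fewer). Then $\deg\pi\le N/(M+1)$, and the module $\pi(u)\Ac$ is generated by $M$ elements. This module is isomorphic to the quotient algebra $\Ac'=\Ac/\mathrm{Ann}(\pi(u))$. For each maximal ideal $\mathfrak m$ of $\kappa[T]$, the algebra $\Ac'/\mathfrak m\Ac'$ has dimension $\le M$ over $\kappa[T]/\mathfrak m$. It has a basis of monomials closed under division, and such a basis lies in $E_M$. By Nakayama's lemma, $E_M$ generates $\Ac'$, that is, $\pi(u)\Ac=\pi(u)V_M$. Hence $\lambda(\mu_M(u)\pi(u)g\Ac)=0$ and $\mu\mid\mu_M\pi$. This proves \eqref{eq:defect}.

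The polynomial $\mu_1$ is the minimal polynomial of the sequence $(\lambda(gu^j))_j$, and $2N$ terms determine it. Similarly, $\mu_{2M}/\mu_M$ is the least common multiple of the minimal polynomials of the sequences
\[
\bigl(\lambda(\mu_M(u)\,g\,W u^j)\bigr)_{j\ge0},\qquad W\in E_{2M}.
\]
These polynomials divide $\mu/\mu_M$, so $2\lceil N/M\rceil$ terms of each sequence suffice. The exponents in $E_{2M}$ are covered by $\Oc(\log^4N)$ boxes of volume $\Oc(M)$. Proposition~\ref{prop:composition} and fast Pad\'e approximation therefore give $\mu_{2M}$ in $\Oe(N)$ operations. By \eqref{eq:defect}, $\mu_M=\mu$ as soon as $M\ge N$.

For the last claim we use Shoup's formula \cite{Sh94}. Let $\chi$ be the minimal polynomial of $u$ and write $\sum_j\lambda(gu^j)T^{-j-1}=R_g/\chi$. If $g=G(u)$, then $R_g\equiv GR_1\bmod\chi$, and $R_1$ is invertible modulo $\chi$ because $\lambda$ is nondegenerate. \qed
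\end{proof}

In particular, a unit of $\Ac$ can be inverted in $\Oe(N)$ operations, using its minimal polynomial and one composition.

\subsection{Norms and directed evaluation}

\begin{lemma}\label{lem:norm}
Let $\psi\in\Lambda[z]$ be monic of degree $r$, with $\psi(0)$ invertible, and let $\phi\in(\Lambda[z]/\psi)[x]$ be monic of degree $m$. The norm of $\phi$ in $\Lambda[x]$ can be computed with $\Oe(r^2m)$ operations in $\Lambda$.
\end{lemma}

\begin{proof}
Work over $\Lambda'=\Lambda[y]/(y^{rm+1})$ and let $\chi$ be the characteristic polynomial of $u=z\,y^m\phi(1/y)\in\Lambda'[z]/\psi$. Then $\chi(0)/\psi(0)$ is the reversal of the required norm. Write $S=\sum_j\lambda(u^j)T^{-j-1}=R/\chi$. Since $u\equiv z$, we have $(\chi,R)\equiv(\psi,1)$ modulo $y$. Suppose that we know $\chi_0=\chi+E$, with $\deg E<r$ and $E\equiv0\bmod y^j$. Then
\[
S\chi_0\equiv R\bmod y^j,\qquad S\chi_0^2\equiv R\chi_0+RE\bmod y^{2j}.
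\]
Modulo $(\chi_0,y^{2j})$, the error $E$ is thus the quotient of the polynomial parts of $S\chi_0^2$ and $S\chi_0$, the latter being $1$ modulo $y$. This doubles the precision and uses only $2r$ terms of $S$. Proposition~\ref{prop:composition} gives these terms with $\Oe(r)$ operations in $\Lambda'$. \qed
\end{proof}

In our applications, a translation of $z$ makes $\psi(0)$ invertible. The next lemma is the directed evaluation of \cite{HoLe20}, to which we add $p$-th roots.

\begin{lemma}\label{lem:directed}
Let $\kappa\supset k$ be a perfect field and let $\psi\in\kappa[z]$ be squarefree of degree $r$. Consider a deterministic algorithm whose inputs lie in $\kappa$, except for at most $C$ of them which are given in $\kappa[z]/\psi$. Its first $C$ steps can be run at all roots of $\psi$ with $\Oe(rC)$ operations in $\kappa$, up to a factor $\log p$ if it extracts $p$-th roots. The result is a factorisation of $\psi$ such that the roots of each factor follow the same path, together with the computed values modulo that factor.
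\end{lemma}

\begin{proof}
Run the algorithm modulo $\psi$. When a zero test splits the current modulus, continue with the factor of larger degree and set the other aside. The factors set aside have degrees $\le r/2$ and total degree $\le r$. Reduce the inputs modulo them by remainder trees and restart on each. The recursion has depth $\Oc(\log r)$. To extract the $p$-th root of $g$, note that $z^p$ generates the algebra, which is a product of perfect fields. Proposition~\ref{prop:ann} gives $g=\sum c_iz^{pi}$, and then $g^{1/p}=\sum c_i^{1/p}z^i$. \qed
\end{proof}

\section{The radical of the index}\label{sec:radical}

Put $(f_1,f_2,f_3)=(f,\partial_xf,\partial_tf)$. Their common zeros in $\overline k^2$ are the singular points of the curve. As $k$ is perfect, integral closure commutes with extension of constants and with completion. Hence the roots of $D$ are the $t$-coordinates of the singular points. Moreover $h_D=\sum_Q\delta_Q$, where $\delta_Q\ge1$ is the valuation of the index of the Hensel factor of $f$ at the singular point $Q$.

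\subsection{Choice of coordinates}

Within our cost we can find a vertical line which misses the singular points. We only ask the horizontal line to meet few of them.

\begin{lemma}\label{lem:lines}
With $\Ot(dn+d\,h_D)$ operations, one can translate $t$ and $x$ so that
\begin{enumerate}
\item the polynomials $f_i(0,x)$ have no common root;
\item $f(0,0)\ne0$ and $\deg f(t,0)=n$;
\item $P=\gcd_i f_i(t,0)$ has degree $c\le n/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $h_D$ values of $t$ violate Point 1, and a batch of $n$ values is tested in $\Ot(dn)$ operations by multipoint evaluation and gcds. This fixes the translation of $t$. Next, at most $2d$ values of $x$ violate Point 2. For Point 3, put $P_{x_0}=\gcd_if_i(t,x_0)$. We claim that $\sum_{x_0}\deg P_{x_0}\le3h_D$.

Let $t_0$ be a root of $P_{x_0}$ of multiplicity $e$, and move the singular point $Q=(t_0,x_0)$ to the origin. Let $W=W_0+W_1x+\cdots$ be the Hensel factor of $f$ at $Q$. Its cofactor is a unit at $Q$, so $\ord W_0\ge\max(e,2)$ and $\ord W_1\ge e$. The monic polynomial $\zeta=(W-W_0)/x$ satisfies
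\[
\zeta^2\equiv W_1\zeta-W_0\,(\zeta-W_1)/x\mod W.
\]
Thus $\zeta/t^j$ is integral for $j=\lfloor\max(e,2)/2\rfloor$, and $\delta_Q\ge j\ge e/3$. The claim follows by summing over $Q$.

At most $3d\,h_D/n$ values therefore violate Point 3. A batch of $d$ values is tested in $\Ot(dn)$ operations. \qed
\end{proof}

\subsection{A box algebra containing the singular points}

\begin{lemma}\label{lem:relation}
Let $h_1,h_2,h_3\in k[y,z]$ have degree $\le b$ in $z$, their coefficients of $z^j$ having degree $\le a+cj$, with $c\ge0$. Suppose that the $h_i(y,0)$ have no common root and that $\deg h_1(y,0)=a\ge1$. Given $M\ge1$, one can compute $R$ such that
\[
1-z^MR\in(h_1,h_2,h_3),\qquad\deg_zR<b,\qquad\deg_yR\le3a+c(M+b),
\]
with $\Ot\bigl((M+b)(a+c(M+b))\bigr)$ operations.
\end{lemma}

\begin{proof}
Give $y^iz^j$ the weight $i-cj$, and give a series the largest weight of its terms. The $h_i$ have weight $\le a$, and $h_1/y^a$ is a polynomial in $1/y$ and $y^cz$ with nonzero constant term. Let $W\in k[y,z]/(z^M)$ have weight $\Oc(a)$. Expand $W/h_1$ in $k((1/y))[z]/(z^M)$, and let $Q$ be the sum of the terms with nonnegative exponent in $y$. Then $W-Qh_1$ has weight $<a$, and it is zero if $h_1$ divides $W$. Computing $Q$ is a division of power series in $1/y$ and $y^cz$, at precisions $\Oc(a+cM)$ and $M$.

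Extended gcds give $u_2,u_3\in k[y]$ of degrees $<a$ such that $g=u_2h_2+u_3h_3$ is $1$ modulo $(h_1,z)$. The weight of $g$ is at most $2a$. Apply Newton's iteration $V\leftarrow V(2-gV)$ from $V=1$, reducing as above after each step. We get $V$ of weight $<a$ with $Vg\equiv1$ modulo $(h_1,z^M)$. One more division gives $U$ of weight $\le2a$ with $1-Vg\equiv Uh_1\bmod z^M$. Take $U$ and $V$ of degrees $<M$ in $z$. Then $R=(1-Uh_1-Vg)/z^M$ has the stated degrees. \qed
\end{proof}

Assume the conclusions of Lemma~\ref{lem:lines}. Put $s=1/t$, $\tilde P(s)=s^cP(1/s)$ and $\tilde f_i(s,x)=s^nf_i(1/s,x)$. By Point 2, $\tilde P$ has degree $c$ and is a gcd of the $\tilde f_i(s,0)$, and $\tilde f_1(s,0)$ has degree $n$. The change of variable $x=\tilde P(s)/Y$ will dispose of the singular points on the line $x=0$. Define
\[
H_i(s,Y)=Y^d\,\tilde f_i(s,\tilde P/Y)\big/\tilde P\ \in k[s,Y].
\]
These polynomials have bidegree at most $(2n,d)$ and are computed in $\Ot(dn)$ operations. Let $Z$ be the set of their common zeros with $s\tilde P(s)\ne0$. Since $H_1(s,0)=s^n\tilde P^{d-1}$, we have $Y\ne0$ on $Z$. Hence $Z$ corresponds bijectively to the singular points with $P(t)\ne0$.

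\begin{proposition}\label{prop:pair}
With $\Ot(dn)$ operations, one can compute $R_1,R_2\in k[s,Y]$ such that $s^{60n}-R_1$ and $Y^{12d}-R_2$ vanish on $Z$ and define a box algebra.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:relation} to $h_i=y^df_i(z,P(z)/y)/P(z)$, with $(d,2n,0)$ in place of $(a,b,c)$ and with $M=55n$. The hypotheses hold by Points 1 and 2 of Lemma~\ref{lem:lines} and because $f$ is monic. The $h_i$ vanish at $(y,z)=(Y/s^c,1/s)$ for $(s,Y)\in Z$. We may thus take $R_1=s^{5n}R(Y/s^c,1/s)$. As $3dc+2n\le5n$, this is a polynomial, of bidegree at most $(5n,3d)$.

Apply the lemma again to $h_i=\tilde f_i(y,\tilde P(y)z)/\tilde P(y)$, with parameters $(n-c,d,c)$ and $M=11d$. These polynomials vanish at $(y,z)=(s,1/Y)$ for $(s,Y)\in Z$. We take $R_2=Y^dR(s,1/Y)$, of bidegree at most $(15n,d)$.

Both $R_1$ and $R_2$ have weight at most $1/12+1/4$ in the sense of Definition~\ref{def:box}. \qed
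\end{proof}

\paragraph{Proof of Theorem~\ref{thm:radical}.}
Let $\Ac$ be the algebra of Proposition~\ref{prop:pair}, of dimension $\Oc(dn)$. By Proposition~\ref{prop:ann}, compute the minimal polynomial $T^{j_i}\chi_i(T)$ of $H_i$ in $\Ac$, where $\chi_i(0)\ne0$. By Proposition~\ref{prop:composition}, compute $g=\prod_i\chi_i(H_i)$. In a local factor of $\Ac\otimes\overline k$, the element $g$ is a unit if the three $H_i$ vanish at the corresponding point, and it is zero otherwise.

Compute the annihilator $\mu\in k[s]$ of $g$. Its roots are the $s$-coordinates of the points of $\Ac$ where all the $H_i$ vanish. These points include $Z$, and the others satisfy $s\tilde P(s)=0$. Every root of $P$ is a root of $D$, and $D(0)\neq0$. Hence the nonzero roots of $\mu\tilde P$ are exactly the inverses of the roots of $D$, and a squarefree part gives the radical.

After Lemma~\ref{lem:lines}, all steps are deterministic and cost $\Oe(dn)$. In that lemma, at most $2d+h_D=\Oc(dn)$ values of each translation are rejected, so random values succeed in expected time $\Ot(dn)$. Finally, to decide whether $D=1$, run the deterministic algorithm for the time it needs when $h_D=0$. \qed

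\section{Triangular local bases}\label{sec:local}

In this section, $\kappa\supset k$ is a perfect field and $f\in\kappa[t][x]$ is monic and separable of degree $d$. We work at the prime $t$, and $\delta\ge1$ denotes the valuation of the index.

A \emph{branch} is a monic irreducible $F\in\kb[[t]][x]$. We write $d_F$ for its degree and $w_F(g)=\ord_tg(\xi)$, where $\xi$ is any root of $F$. The \emph{contact} $\langle F,G\rangle=w_F(G)/d_G$ of two branches is the mean order of the differences of their roots, and $d_Fd_G\langle F,G\rangle$ is their intersection multiplicity; see \cite{GaPl15} for this notion in any characteristic.

Put $w(g)=\min_{F\mid f}w_F(g)$. Then $g(\theta)/t^\eta$ is integral if and only if $w(g)\ge\eta$. Consequently $\eta_i=\ord_ta_i$ is the largest integer $\eta$ such that some monic $g$ of degree $i$ has $w(g)\ge\eta$. Any such $g$ can serve as the $i$-th numerator, and it matters only modulo $t^{\eta_i}$ (compare \cite[Theorem 1.4]{St18}). We have $\delta=\sum\eta_i$.

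\subsection{The forest of charts}

We use the same terms in a plane $(u,y)$, with $u$ in the role of $t$. Given coprime $e,h\ge1$ and $z\in\kb^\times$, take $0\le i<e$ and $j$ with $je-ih=1$. The associated \emph{toric substitution} is
\[
\pi:(u,y)\mapsto\bigl(u^e(z+y)^i,\ u^h(z+y)^j\bigr).
\]

\begin{lemma}\label{lem:toric}
The map $\pi$ induces a bijection $\tilde G\mapsto G$ from the branches through the origin to the branches whose roots $\xi$ are such that $\xi^e/u^h$ has residue $z$. We have
\[
d_G=e\,d_{\tilde G},\qquad\langle F,G\rangle=h/e+\langle\tilde F,\tilde G\rangle/e^2.
\]
Up to units of $\kb[[u,y]]$, such a $G$ pulls back to $u^{hd_G}\tilde G$, and any other branch pulls back to a power of $u$.
\end{lemma}

\begin{proof}
The map $\pi$ has the rational inverse $(u^j/y^i,\ y^e/u^h-z)$. Near the origin it is a chart of a sequence of point blow-ups, with exceptional curve $u=0$. So $\pi$ and its inverse exchange the primitive parametrisations of the two kinds of branches, and $\tilde G$ is the strict transform of $G$. Comparing the orders of the first coordinates gives the degrees. Each factor $y-\xi$ of $G$ has order $h$ along the exceptional curve, which gives the exponent $hd_G$. Finally, the order of $G\circ\pi$ along a primitive parametrisation of $\tilde F$ is
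$d_Fd_G\langle F,G\rangle=h\,d_Gd_{\tilde F}+d_{\tilde F}d_{\tilde G}\langle\tilde F,\tilde G\rangle$. \qed
\end{proof}

A \emph{chart} is a map $\Psi=(T(u,y),X(u,y))$ obtained from $(t,x)=(u,x_0+y)$ by toric substitutions and by \emph{shifts} $y\mapsto y+S$, with $S\in u\,\kb[u]$. Let $m$ be the product of the integers $e$ involved. Then $T$ is $u^m$ times a unit. By Lemma~\ref{lem:toric}, $\Psi$ maps the branches through the origin injectively to branches, and there is a constant $c_\Psi$ such that
\begin{equation}\label{eq:chart}
d_G=m\,d_{\tilde G},\qquad\langle F,G\rangle=c_\Psi+\langle\tilde F,\tilde G\rangle/m^2.
\end{equation}

\begin{definition}
A \emph{node} $\nu$ is a pair $(\Psi,\gamma_0)$, with $\Psi$ a chart and $\gamma_0\ge0$ rational. Its set $\Dc_\nu$ consists of the images $G$ of the branches $\tilde G$ whose roots have order $>\gamma_0$. The \emph{roots of $\nu$} are the roots in $y$ of $f\circ\Psi$ of order $>\gamma_0$, and $N_\nu$ is their number. We put $m_\nu=m$, $d_\nu=m_\nu N_\nu$ and $\alpha_\nu=c_\Psi+\gamma_0/m^2$.
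\end{definition}

Thus $d_\nu$ is the total degree of the branches of $f$ in $\Dc_\nu$. We build a forest with one \emph{top node} $((u,x_0+y),0)$ for each singular point $(0,x_0)$. A node with $N_\nu=1$ is a \emph{leaf}. We identify it with its branch $F$ of $f$, and put $\phi_\nu=F$ and $\ell_\nu=0$.

A node with $N=N_\nu\ge2$ is \emph{internal}. Let $\gamma$ be the maximum, over all shifts, of the least order of its roots. This maximum exists. Indeed, the orders have denominators $\le N$, and if they were unbounded then all roots would equal one series of $\kb[[u]]$, so that $f$ would have a multiple branch. Apply an optimal shift to $\Psi$. It has order $>\gamma_0$, so it does not change $\Dc_\nu$. Let $\phi_\nu$ be the image of the branch $y=0$, and put
\[
\beta_\nu=c_\Psi+\gamma/m^2,\qquad\ell_\nu=\beta_\nu-\alpha_\nu.
\]
Write $\gamma=h/e$ in lowest terms. Give $u$ weight $1$ and $y$ weight $\gamma$. The initial form of $f\circ\Psi$, that is, the sum of its terms of least weight, is a monomial in $u$ times
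\begin{equation}\label{eq:initial}
y^{N_0}\prod_{z\ne0}(y^e-zu^h)^{N_z}.
\end{equation}
Each $z$ with $N_z>0$ gives a child of $\nu$ with $N_z$ roots:
\begin{itemize}
\item if $z=0$, the child is $(\Psi,\gamma)$;
\item if $z\ne0$ and $e=1$, it is $(\Psi',\gamma)$, where $\Psi'$ is $\Psi$ shifted by $zu^h$;
\item if $z\ne0$ and $e>1$, it is $(\Psi\circ\pi,0)$.
\end{itemize}
The shift being optimal, all $N_z$ are $<N$, so the forest is finite. The following properties come from \eqref{eq:chart} by comparing the leading terms of the roots.
\begin{enumerate}
\item[(a)] The degree of each branch in $\Dc_\nu$ is a multiple of $m_\nu=\deg\phi_\nu$.
\item[(b)] The children $\mu$ of $\nu$ satisfy $\alpha_\mu=\beta_\nu$ and $m_\nu\mid m_\mu$. The $\Dc_\mu$ are disjoint subsets of $\Dc_\nu$, and they cover the branches of $f$ in $\Dc_\nu$.
\item[(c)] Let $\mu$ be a child of $\nu$, $F\in\Dc_\mu$ and $G\in\Dc_\nu$. If $G\notin\Dc_\mu$, then $\langle F,G\rangle\le\beta_\nu$. If $G=\phi_\nu$ or $G$ belongs to some child of $\nu$, then $\langle F,G\rangle\ge\beta_\nu$.
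\end{enumerate}
We count each node among its own ancestors. The precision needed at $\nu$ is measured by
\[
\sigma_\nu=\sum_{\mu\text{ ancestor of }\nu}d_\mu\ell_\mu.
\]
Let $c_j(u)$ be the coefficient of $y^j$ in $f\circ\Psi$. Then
\begin{equation}\label{eq:weight}
\ord c_N+N\gamma=m_\nu\sigma_\nu,
\end{equation}
with $\gamma_0$ in place of $\gamma$ for a leaf. Indeed, the left side is the least weight of $f\circ\Psi$. This least weight is $0$ at a top node when $y$ has weight $0$. Raising the weight of $y$ from $\gamma_0$ to $\gamma$ adds $N(\gamma-\gamma_0)=m_\nu d_\nu\ell_\nu$ to it, and passing to a child multiplies it by the same factor as $m$.

\subsection{Numerators of least degree}

Define functions $J_\nu$ of a real variable, starting from the leaves. For a leaf, $J_\nu(s)=0$ if $s\le0$ and $J_\nu(s)=m_\nu$ otherwise. For an internal node, $J_\nu(s)$ is the least multiple $j\ge0$ of $m_\nu$ such that
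\[
\sum_{\mu\text{ child of }\nu}J_\mu(s-j\ell_\nu)\le j.
\]
By induction, $J_\nu\le d_\nu$. Now fix an integer $\eta\ge1$. Put $s_\nu=\eta$ at the top nodes and, going down, $j_\nu=J_\nu(s_\nu)$ and $s_\mu=s_\nu-j_\nu\ell_\nu$ for each child $\mu$ of $\nu$. For $\nu$ internal, put $r_\nu=(j_\nu-\sum_\mu j_\mu)/m_\nu$, the sum being over its children. Define
\begin{equation}\label{eq:G}
G_\eta=\frac{f}{\prod_{F\text{ leaf},\ j_F=0}F}\ \prod_{\nu\text{ internal}}\phi_\nu^{\,r_\nu}.
\end{equation}

\begin{proposition}\label{prop:numerators}
The polynomial $G_\eta$ has least degree among the monic $g$ with $w(g)\ge\eta$. Moreover:
\begin{enumerate}
\item each leaf with $j_F=0$ satisfies $\eta\le\sigma_F$;
\item group the internal nodes into sets $C$ on which the depth, $\sigma_\nu$ and $r_\nu$ are constant. Then $w(G_\eta)\ge\eta$ still holds if each product $\prod_{\nu\in C}\phi_\nu$ is truncated modulo $t^{\lceil\sigma_\nu\rceil}$.
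\end{enumerate}
\end{proposition}

\begin{proof}
All branches of $f$ divide $G_\eta$, except possibly the leaves with $j_F=0$. Let $F$ be such a leaf. For a node $\nu\neq F$, let $b_\nu$ be the sum of the $\ell_\mu$ over the common ancestors of $\nu$ and $F$. By (c), $w_F(\phi_\nu)\ge m_\nu b_\nu$. The factors of $G_\eta$ attached to a node $\mu$ and its descendants have total degree $j_\mu$. Adding the inequalities gives
\[
w_F(G_\eta)\ge\sum_{\mu\text{ ancestor of }F}j_\mu\ell_\mu=\eta-s_F\ge\eta.
\]
Since $j_\mu\le d_\mu$, this also proves Point 1.

For Point 2, choose $\nu_0\in C$ with $b_{\nu_0}$ maximal. The nodes of $C$ have disjoint sets of branches, so those below a node $\mu$ satisfy $\sum m_\nu\le d_\mu$. Hence $\sum_{\nu\in C}m_\nu b_\nu\le\sigma_{\nu_0}$. The lower bound that we used for $w_F(\prod_C\phi_\nu)$ is therefore preserved by the truncation.

For minimality, we prove the following claim by induction from the leaves. Let $g$ be a product of branches in $\Dc_\nu$, of degree $j$, such that $w_F(g)\ge\alpha_\nu j+s$ for all branches $F$ of $f$ in $\Dc_\nu$. Then $j\ge J_\nu(s)$. For a leaf, $s>0$ forces $g\ne1$, and (a) applies. For an internal node, let $g_\mu$ be the part of $g$ in the child $\mu$. By (c), each branch $F$ of $f$ in $\Dc_\mu$ satisfies
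\[
w_F(g_\mu)\ge\alpha_\nu j+s-\beta_\nu(j-\deg g_\mu)=\alpha_\mu\deg g_\mu+s-j\ell_\nu.
\]
Thus $j\ge\sum_\mu\deg g_\mu\ge\sum_\mu J_\mu(s-j\ell_\nu)$. As $m_\nu\mid j$, the claim follows.

Now let $g$ be monic with $w(g)\ge\eta$. Branches through different points have contact $0$. By the claim, the Hensel factor of $g$ at a singular point with top node $\nu$ has degree $\ge J_\nu(\eta)$. At a smooth point with branch $F$, the ring $\kb[[t]][x]/(F)$ is integrally closed, so $g\in(t,F)$ and the Hensel factor has degree $\ge d_F$. Summing gives $\deg g\ge\deg G_\eta$. \qed
\end{proof}

\begin{corollary}\label{cor:local}
Put $G_0=1$. For $i<d$, we have $\eta_i=\max\{\eta:\deg G_\eta\le i\}$, and $x^{i-\deg G_{\eta_i}}G_{\eta_i}$ is an $i$-th numerator of a triangular basis at $t$.
\end{corollary}

\section{Complexity and proof of the main result}\label{sec:complexity}

We keep the notation of Section~\ref{sec:local}. Let $q_\nu$ be the largest power of $p$ dividing $N_\nu$, with $q_\nu=1$ if $p=0$. Put $\rho_\nu=\lceil\sigma_\nu\rceil$ for an internal node and $\rho_\nu=\lfloor\sigma_\nu\rfloor$ for a leaf. A chart is stored as its list of substitutions, consecutive shifts being merged. This list has length $\Oc(\log d)$, since each toric step at least doubles $m$.

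\paragraph{Cost of one node.}

\begin{lemma}\label{lem:node}
Given a node $\nu$, one can compute $\phi_\nu\bmod t^{\rho_\nu}$ and, if $\nu$ is internal, an optimal shift of degree $\le2m_\nu\sigma_\nu$ and the form \eqref{eq:initial}. This takes $\Oe(q_\nu m_\nu d(\sigma_\nu+1))$ operations in the field generated over $\kappa$ by the coefficients of the chart. Only $f\bmod t^{\Oc(\sigma_\nu+1)}$ is read.
\end{lemma}

\begin{proof}
We omit the index $\nu$. If $\nu$ is a leaf with $\rho\le1$, return $(x-x_0)^m$ at once.

\emph{Evaluation.} Let $M=\Oc(m(\sigma+1))$. The quotient by $(u^M,y^{N+1})$ is a box algebra of dimension $\Oc(d(\sigma+1))$. Since $u^m\mid T$, only $f\bmod t^{\lceil M/m\rceil}$ contributes to $f\circ\Psi$ in this algebra. Hence $\Oc(\log d)$ compositions and powerings give $c_0,\ldots,c_N\bmod u^M$ in $\Oe(d(\sigma+1))$ operations.

\emph{Finding the shift.} The least order of the roots of $\nu$ in the current chart is
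\[
\gamma_1=\min_{j<N}\frac{\ord c_j-\ord c_N}{N-j}.
\]
The chart is optimal unless $\gamma_1$ is an integer and the initial form for this weight is a monomial times $(y-zu^{\gamma_1})^N$. Suppose that this is the case. An optimal shift $S$ then has order $\gamma_1$. Put $\tau=\min(\gamma-\gamma_1,\gamma_1-\gamma_0)>0$ and write
\[
f\circ\Psi=V(u)\prod_{\xi}(y-\xi)\prod_{\xi'}(1-y/\xi'),
\]
where $\xi$ runs over the roots of $\nu$ and $\xi'$ over the other roots. We have $\ord(\xi-S)\ge\gamma$ and $\ord\xi'\le\gamma_0$. When $y$ has weight $\gamma_1$, all terms of $(f\circ\Psi)/V-(y-S)^N$ thus have weight $\ge N\gamma_1+\tau$. The integer $N'=N/q$ is nonzero in $\kappa$ and equals $\binom Nq$ there. Comparing the coefficients of $y^{N-q}$ and $y^N$ gives
\[
-\frac{c_{N-q}}{N'c_N}=S^q+\Oc(u^{q\gamma_1+\tau}).
\]
Write the left side as $\sum b_iu^i$ and apply the shift
\begin{equation}\label{eq:shift}
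S'=\sum_{\gamma_1\le i\le2\gamma_1}b_{qi}^{1/q}\,u^i.
\end{equation}
As $\tau\le\gamma_1$, we have $\ord(S-S')\ge\gamma_1+\tau/q$, so $\gamma_1$ increases by at least $\tau/q$.

Each step therefore multiplies $\gamma_1-\gamma_0$ by at least $1+1/q$, or multiplies $\gamma-\gamma_1$ by at most $1-1/q$. Until we stop, both quantities lie between $1/d$ and $\gamma\le m\sigma$. So there are $\Oc(q\log(d(\sigma+1)))$ steps. A step uses the $c_j$ up to order $\ord c_N+2N\gamma_1$, which is at most $2m\sigma$ by \eqref{eq:weight}. We find a sufficient $M$ by doubling.

For a leaf, the same iteration applies with $q=1$, $\gamma=\infty$ and $S$ equal to the root. We stop when $\gamma_1\ge m\rho$, and again $M=\Oc(m(\sigma+1))$ suffices.

\emph{Computing $\phi_\nu$.} Put $T_0=T(u,0)$ and $X_0=X(u,0)$. Through $t=T_0$, the ring $\kb[u]/(u^{m\rho})$ is free over $\Lambda=\kb[t]/(t^\rho)$, with basis $1,\ldots,u^{m-1}$. The characteristic polynomial of $X_0$ is $\phi_\nu\bmod t^\rho$. This also holds for a leaf, because its root is now zero modulo $u^{m\rho}$. To find the coordinates of an element in this basis, find them modulo $t^{\lceil\rho/2\rceil}$, subtract their contribution by a composition with $(u,T_0)$, divide by $T_0^{\lceil\rho/2\rceil}$ and recurse. This costs $\Oe(m\rho)$. Applied to $u^m$ and $X_0$, it presents the ring as $\Lambda[u]/\psi$ and expresses $X_0$ in it. Lemma~\ref{lem:norm} then gives the norm of $x-X_0$ in $\Oe(m^2\rho)$ operations. \qed
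\end{proof}

\paragraph{Cost of the whole forest.}

\begin{lemma}\label{lem:total}
The costs of the algorithm of Lemma~\ref{lem:node} at all nodes add up to $\Oe(d\delta)$. Moreover $\sum_\nu(\sigma_\nu+1)=\Oc(\delta\log^2d)$, and $\sigma_\nu=\Oc(\delta)$ for all $\nu$.
\end{lemma}

\begin{proof}
For a leaf $F$, let $\delta_F$ be the valuation of its index and let $I_F=d_Fw_F(f/F)$. The classical formula for the index of a product reads $\delta=\sum_F(\delta_F+I_F/2)$. We also use that $\delta_F\ge\sum_{i<d_F}\lfloor w_F(g_i)\rfloor$ for any monic $g_i$ of degree $i$. Suppose that $F$ passes through $(0,x_0)$. If $d_F=1$ or $w_F(x-x_0)=1/d_F$, then $\delta_F=0$. Otherwise the powers of $x-x_0$ give $\delta_F\ge\lfloor d_F/2\rfloor\ge d_F/3$. Call $F$ and its ancestors \emph{light} if $\delta_F=0$ and $I_F<d_F$.

\emph{Light nodes.} Let $F$ be a light leaf. Its point is singular, so another branch of $f$ passes through it. Thus $d_F>I_F\ge1$ and $w_F(x-x_0)=1/d_F$. Any other branch $G$ of $f$ through this point has $w_G(x-x_0)>1/d_F$, since otherwise $w_F(G)\ge d_Gw_G(x-x_0)\ge1$. So the top node has $\gamma=1/d_F$ and needs no shift, $F$ is one of its children, and no other leaf below it is light. Both nodes have $\sigma=1+I_F/d_F<2$, and each costs $\Oe(d)$. There are at most $2\delta$ light nodes.

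\emph{Other leaves.} They satisfy $d_F\le3\delta_F+I_F$. By (c), $\sigma_F=w_F(f/F)+d_F\alpha_F$. Let $\nu$ be the parent of $F$ and $m=m_\nu$. If $m=d_F$, the other branches of $f$ in $\Dc_\nu$ have total degree $\ge d_F$, so $d_F^2\alpha_F\le I_F$. Otherwise $m\le d_F/2$, and the polynomials $x^i\phi_\nu^j$ with $i<m$ and $j<d_F/m$ give
\[
\delta_F\ge m\sum_{j<d_F/m}(jm\alpha_F-1)\ge d_F^2\alpha_F/4-d_F.
\]
In both cases $d_F(\sigma_F+1)=\Oc(\delta_F+I_F)$. Therefore
\begin{equation}\label{eq:leaves}
\sum_{F\text{ not light}}d_F(\sigma_F+1)=\Oc(\delta).
\end{equation}

\emph{Summation.} Fix $s\ge0$, $q$ and $i$. Consider the nodes which are not light and satisfy $\sigma_\nu+1>s$, $q_\nu=q$ and $2^i\le m_\nu<2^{i+1}$. Along a path, these nodes have the same $m_\nu$ and strictly decreasing $N_\nu$, all divisible by $q$. By induction on $N_\nu$, at most $2N_\nu/q-1$ of them lie in the subtree of any one of them $\nu$. The sum of $q_\mu m_\mu$ over those nodes is at most $2d_\nu$. The leaves below $\nu$ are not light and have $\sigma_F\ge\sigma_\nu$. There are $\Oc(\log^2d)$ pairs $(q,i)$, so
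\[
\sum_{\nu\text{ not light},\ \sigma_\nu+1>s}q_\nu m_\nu\ \le\ \Oc(\log^2d)\sum_{F\text{ not light},\ \sigma_F+1>s}d_F.
\]
Integrate over $s$ and use \eqref{eq:leaves}. The sum of $q_\nu m_\nu(\sigma_\nu+1)$ over the nodes which are not light is $\Oc(\delta\log^2d)$. Together with \eqref{eq:leaves}, this proves all the claims. \qed
\end{proof}

\paragraph{Cost of a local basis.}

\begin{proposition}\label{prop:local}
There is a deterministic algorithm which computes the $\eta_i$ and the numerators, in $(\kappa[t]/t^{\eta_i})[x]$, of a triangular basis at $t$ with $\Oe(d\delta)$ operations in $\kappa$. It does not need to know $\delta$, and it reads only $f\bmod t^{\Oc(\delta)}$.
\end{proposition}

\begin{proof}
A \emph{packet} is a squarefree $\psi\in\kappa[z]$ whose roots index distinct nodes of the same depth, the coefficients of their charts being given in $\kappa[z]/\psi$. The nodes of a given depth satisfy $\sum m_\nu\le d$. By Lemma~\ref{lem:total}, we may spend an extra $\Oe(d(\sigma_\nu+1))$ operations on each node. No $p$-th root is used below unless $p\le d$.

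\emph{Building the forest.} The top packet is the squarefree part of $\gcd_if_i(0,x)$. On each packet, use Lemma~\ref{lem:directed} to run Lemma~\ref{lem:node}, followed for internal nodes by the squarefree factorisation of the polynomial in $Z=y^e/u^h$ defined by the product in \eqref{eq:initial}. Start with a number of steps equal to the size of the chart, and double it on the factors which have not finished. Each node is charged its own cost, up to the overhead of Lemma~\ref{lem:directed}, so the total is $\Oe(d\delta)$. The packet is split into packets on which all numerical data are constant.

The children with $z=0$ form a packet. Each squarefree factor $\psi'$ gives a reduced box algebra $\kappa[z,Z]/(\psi,\psi')$, of dimension $r\le d$, whose points index other children. The element $Z+cz$ generates this algebra unless $c=-(Z_1-Z_2)/(z_1-z_2)$ for two points with $z_1\ne z_2$. Such pairs of points are the zeros of the triangular set
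\[
\psi(z_1),\qquad\frac{\psi(z_1)-\psi(z_2)}{z_1-z_2},\qquad\psi'(z_1,Z_1),\qquad\psi'(z_2,Z_2).
\]
The bad values of $c$ are thus the roots of a minimal polynomial in a box algebra of dimension $<r^2$. We compute this polynomial and find a non-root in $\Oe(r^2)$ operations. The minimal polynomial of $Z+cz$ is the new packet. Propositions~\ref{prop:ann} and~\ref{prop:composition} express $z$, $Z$ and the charts in terms of the new generator. We keep the expression $\zeta$ of $z$, which maps each node to its parent. All this costs $\Oe(d(\sigma_\mu+1))$ per child $\mu$.

\emph{Making the exponents constant on packets.} First go up from the deepest level. For a packet $\psi$, the norm of $x-\zeta$ has the parents as roots, the multiplicity of a parent being its number of children in $\psi$. Compute it by Lemma~\ref{lem:norm}, and split the packets of these parents by gcds with its squarefree factors. After this pass, two nodes of a packet have the same multiset of functions $J_\mu$ at their children, hence the same $J_\nu$.

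Then go down. Split each packet $\psi$ by the polynomials $\gcd(\psi,\psi_0(\zeta))$, where $\psi_0$ runs over the pieces of its parent packet. Now all nodes of a packet have their parents in one packet. So $s_\nu$, $j_\nu$ and $r_\nu$ are constant on packets, for every $\eta$. The packets of each depth have total degree $\le d$, so both passes cost $\Oe(d)$ per node. At the end, reduce the $\phi_\nu$ modulo the final packets by remainder trees.

\emph{Expanding.} For a packet $C$, the product $\prod_{\nu\in C}\phi_\nu\bmod t^{\rho_\nu}$ is a norm. Lemma~\ref{lem:norm} gives it in $\Oe(|C|^2m_\nu\rho_\nu)\subset\Oe(d\,|C|\rho_\nu)$ operations. The exponents in \eqref{eq:G} and the $\eta_i$ depend only on the numerical data. By Proposition~\ref{prop:numerators}, these truncated norms suffice to form a valid $G_\eta\bmod t^\eta$. Product trees and one division do this in $\Ot(d\eta)$ operations. Since $\sum\eta_i=\delta$, Corollary~\ref{cor:local} concludes. \qed
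\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Compute the radical of $D$ by Theorem~\ref{thm:radical}. For a squarefree $P\in k[t]$ and $\eta\ge1$, the substitution $t\mapsto z+\tau$ is an isomorphism
\begin{equation}\label{eq:iso}
k[t]/(P^\eta)\longrightarrow k[z,\tau]/(P(z),\tau^\eta).
\end{equation}
By Propositions~\ref{prop:composition} and~\ref{prop:ann}, both directions cost $\Oe(\eta\deg P)$.

For $\sigma=1,2,4,\ldots$, let $P_\sigma$ be the factor of the radical whose roots are not yet treated. Compute $f(z+\tau,x)$ modulo $(P_\sigma(z),\tau^{\Oc(\sigma)})$. Run Proposition~\ref{prop:local} at the roots of $P_\sigma$ by Lemma~\ref{lem:directed}, allowing the precision and the number of steps which suffice when $\delta\le\sigma$. Runs which ask for more are postponed to the next round. Every root of $P_\sigma$ has multiplicity $>\sigma/2$ in $D$, so $\sigma\deg P_\sigma\le2h_D$. Each of the $\Oc(\log(dn))$ rounds thus costs $\Oe(dn+d\,h_D)$.

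We obtain a factorisation $\prod_jQ_j$ of the radical and, for each $j$, exponents $\eta_{j,i}$ and numerators. Map these numerators back by \eqref{eq:iso}. Put $a_i=\prod_jQ_j^{\eta_{j,i}}$, and let $g_i$ be monic of degree $i$ and congruent to the $i$-th local numerator modulo each $Q_j^{\eta_{j,i}}$. The family $(g_i(\theta)/a_i)_i$ is a basis above every point of $\overline k$, hence a basis of $B$. As $\sum_i\deg a_i=h_D$, the conversions and the Chinese remaindering cost $\Oe(d\,h_D)$.

It remains to supply distinct elements of $k$. Let $H=(dn)^{2+o(1)}$ bound the number of steps above. If $p=0$ or $p>H$, use the integers. Otherwise, take an irreducible $\omega\in\mathbb F_p[z]$ of degree $\Oc(\log H)$ with $p^{\deg\omega}>H$. Shoup's deterministic algorithm \cite{Sh90} finds it in $\sqrt p\,(\log H)^{\Oc(1)}$ operations. Run the algorithm over $k'=k[z]/\omega$, in which $z^{1/p}$ is a power of $z$. If a zero divisor appears, replace $\omega$ by a proper factor and restart. This happens fewer than $\deg\omega$ times, and the overhead is polylogarithmic.

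The last run is valid over each field factor of $k'$. The $a_i$ and the radical of $D$ are invariant under extension of constants, so they lie in $k[t]$. A $k$-linear map $k'\to k$ with $1\mapsto1$ sends $B\otimes k'$ to $B$, and applying it to the numerators gives a triangular basis over $k$. This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:radical}. \qed

\section{An illustrative example}\label{sec:example}

We illustrate the local steps on a wildly ramified example. Let $k=\mathbb F_2$ and
\[
f=x^4+t^6x+t^9+t^7+t^6.
\]
Since $\partial_xf=t^6$, the origin is the only singular point and the radical of $D$ is $t$.

\paragraph{The forest.}
The top node $\nu_1$ has $\gamma=3/2$ and initial form $(y^2+u^3)^2$. Thus $\ell_{\nu_1}=3/2$ and $\phi_{\nu_1}=x$. Its only child $\nu_2$ has the chart $(t,x)=(u^2(1+y),u^3(1+y)^2)$, in which
\[
f\circ\Psi=u^{12}(1+y)^6\bigl(y^2+u^2(1+y)+u^3(1+y)^2+u^6(1+y)^3\bigr).
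\]
Here $m=N=q=2$ and the initial form is $u^{12}(y+u)^2$, so a shift is needed. We have $c_0/c_2=u^2+u^3+u^4+\cdots$, and \eqref{eq:shift} gives $S'=u+u^2$. The initial form becomes $u^{12}y(y+u^2)$. Hence $\gamma=2$, $\ell_{\nu_2}=1/2$, and $\nu_2$ has two leaves of degree $2$. The branch $\phi_{\nu_2}$ is congruent modulo $t^4$ to
\[
g=x^2+(t^2+t^3)x+t^3.
\]

\paragraph{The basis.}
The function $J_{\nu_2}(s)$ equals $0$ for $s\le0$, $2$ for $0<s\le1$, and $4$ for $s>1$. Formula \eqref{eq:G} gives
\[
G_1=x,\qquad G_2=G_3=x^2,\qquad G_4=\phi_{\nu_2},\qquad G_5=x\,\phi_{\nu_2},\qquad\deg G_6=4.
\]
So $(\eta_1,\eta_2,\eta_3)=(1,4,5)$ and $D=t^{10}$. As $w(g)\ge4$ and $w(x)\ge1$, a triangular integral basis is
\[
\left(1,\ \frac{\theta}{t},\ \frac{g(\theta)}{t^4},\ \frac{\theta\,g(\theta)}{t^5}\right).
\]
As a check, $b=g(\theta)/t^4+\theta/t$ satisfies $b^2+b=t$.

\end{document}
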